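\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\ms}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
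\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\orh}{\overline{\rho}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}{\mathrm{avg}}
\newcommand{\mm}{\mathrm{m}}
\newcommand{\sd}{\mathsf{d}}

\title[A viscous gas enclosed in an undamped elastic body]{Global strong solutions for a compressible Navier--Stokes--Fourier fluid enclosed in an undamped elastic body of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a viscous, compressible and heat conducting fluid filling a cavity in a three-dimensional linearly elastic body. The interface moves with the fluid, and there is no damping in the body or on the interface. We prove that small, regular and compatible data give rise to a unique global strong solution, which converges to an equilibrium. The cavity is any smooth domain and the outer boundary is only Lipschitz, so the body may trap elastic waves. We show that the decay can then be at best logarithmic, and that the time integral of the fluid unknowns' rates of change is not controlled by the data. Accordingly, the existence proof uses no decay rate. It rests on a Markov type inequality for the elastic field near the interface, and on a maximal regularity theorem in a Banach algebra whose elements are sums of a square integrable oscillation and a drift of bounded variation.
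\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the large time dynamics of a viscous gas surrounded by a thick elastic wall. Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $\mf$ be a domain of class $C^\infty$ such that $\overline{\mf}\subset\Omega$ and such that
\[
\ms:=\Omega\setminus\overline{\mf}
\]
is connected. At rest, the fluid occupies $\mf$ and the solid occupies $\ms$. We write $\Gamma=\partial\mf$, and $n$ is the unit normal to $\Gamma$ pointing into $\ms$. The solid is clamped on a nonempty relatively open set $\Gamma_0\subset\partial\Omega$ and is free on the rest of $\partial\Omega$. If $w$ is its displacement, then at time $t$ the fluid fills the domain $\mf(t)$ bounded by $\{y+w(t,y)\ ;\ y\in\Gamma\}$.

The density $\widetilde\rho$, the velocity $\widetilde v$, the temperature $\widetilde\theta$ and the displacement $w$ obey
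\begin{equation}\label{eq:euler}
\begin{dcases}
\partial_t\widetilde\rho+\div(\widetilde\rho\,\widetilde v)=0 & \text{in }\mf(t),\\
\widetilde\rho\,(\partial_t\widetilde v+(\widetilde v\cdot\nabla)\widetilde v)=\div\widetilde\bT,\qquad \widetilde\bT=\bS(\nabla\widetilde v)-\pi(\widetilde\rho,\widetilde\theta)I & \text{in }\mf(t),\\
c_v\widetilde\rho\,(\partial_t\widetilde\theta+\widetilde v\cdot\nabla\widetilde\theta)-\kappa\Delta\widetilde\theta+\widetilde\theta\,\pi_\theta(\widetilde\rho)\div\widetilde v=\bS(\nabla\widetilde v):\nabla\widetilde v & \text{in }\mf(t),\\
\partial_{tt}w=\div\Sigma(w) & \text{in }\ms,
\end{dcases}
\end{equation}
together with
\begin{equation}\label{eq:bc}
\begin{dcases}
\widetilde v(t,y+w)=\partial_tw,\qquad \widetilde\bT(t,y+w)\Cof(I+\nabla w)\,n=\Sigma(w)n & \text{on }\Gamma,\\
\partial\widetilde\theta/\partial\widetilde n=0 & \text{on }\partial\mf(t),\\
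w=0\ \text{ on }\Gamma_0,\qquad \Sigma(w)n_\Omega=0 & \text{on }\partial\Omega\setminus\Gamma_0.
\end{dcases}
\end{equation}
Here $\widetilde n$ and $n_\Omega$ are the normals to $\partial\mf(t)$ and $\partial\Omega$, and
\[
\bS(Z)=\mu(Z+Z^\top)+\alpha(\operatorname{tr}Z)I,\qquad \Sigma(w)=\mathsf C\,\bD w,\qquad \bD w=\tfrac12(\nabla w+\nabla w^\top).
\]
The constants $\mu$, $\alpha+\frac23\mu$, $\kappa$ and $c_v$ are positive. The elasticity tensor $\mathsf C$ is a constant, symmetric and positive definite operator on symmetric matrices; it need not be isotropic. The pressure is
\[
\pi(\rho,\theta)=\pi_e(\rho)+\theta\,\pi_\theta(\rho),
\]
with $\pi_e$ and $\pi_\theta$ real analytic on $(0,\infty)$. We fix a reference density $\orh>0$, take the reference temperature equal to $1$, and assume
\begin{equation}\label{eq:K}
\pi(\orh,1)=0,\qquad K:=\orh\,\partial_\rho\pi(\orh,1)>0.
\end{equation}
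We also set $\beta=\pi_\theta(\orh)$. The first condition in \eqref{eq:K} means that pressures are measured from the value at which the undeformed wall is in equilibrium. The ideal gas corresponds to $\pi=R_0(\rho\theta-\orh)$. If $\pi_\theta=0$, the temperature decouples and we obtain the barotropic Navier--Stokes--Lam\'e system.

We now review earlier work on viscous fluids in contact with a bulk elastic solid. Strong solutions on a short time interval were constructed by Coutand and Shkoller \cite{CS} for an incompressible fluid; see also \cite{RV,BGT}, and \cite{Maz} for a fluid-filled solid. For a compressible fluid they were obtained by Boulakia and Guerrero \cite{BG} and by Kukavica and Tuffaha \cite{KT}; see also \cite{KLT}.

Global existence for small data is a long-standing question for these systems, since the elastic waves lose energy only through the interface. For incompressible fluids it has been obtained after adding damping to the wave equation, see \cite{IKLT1,IKLT2,KO,IKO}. In \cite{IKO}, the case of a general domain is described as open. We also point to the very recent preprint \cite{Pre}, with which we make no detailed comparison. Without damping, Coutand \cite{Cou} treats the incompressible Navier--Stokes--wave system near a flat interface, and Disser and Luckas \cite{DL} treat an immersed body in a model where the interface is held fixed. For compressible heat conducting fluids, global results are available when the structure is a rigid body \cite{HMTT} or a structurally damped plate \cite{MT}. In both cases the linearized system is exponentially stable up to finitely many modes.

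For a fluid enclosed in a thick wall, the linearized system is very far from exponentially stable. Rays can travel along the outer boundary and never meet the fluid. For linear heat--wave models, smooth solutions decay polynomially under a geometric control condition \cite{RZZ,ZZ,Duy}, whereas in a general geometry one only has logarithmic decay \cite{ZZ,Fat}. Such a rate is much too weak to control the flow of the fluid by integrating the size of the velocity in time.

Here we prove small data global existence for \eqref{eq:euler}--\eqref{eq:bc}. To our knowledge, the following points are new.
\begin{itemize}
\item The fluid is enclosed in an undamped elastic body, the interface moves, and no condition is placed on the shape of the cavity or of the body.
\item The result includes trapping geometries, for which we prove that there is no uniform algebraic decay, however regular the data.
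\item The linearized system has a maximal regularity property on the whole half line which does not depend on any rate of decay.
\end{itemize}

\subsection{Notation}
We write $\|\cdot\|_k$ for the norm of $H^k(\mf)$, and we use the same symbol for spaces of scalar, vector and matrix valued functions. The divergence of a matrix is taken row by row. For $q\in L^1(\mf)$, $q_\av$ is the mean value of $q$ and $q_\mm=q-q_\av$. We set
\[
V=\{\varphi\in H^1(\Omega)^3\ ;\ \varphi=0\text{ on }\Gamma_0\},\qquad a(u,\varphi)=\int_\ms\Sigma(u):\nabla\varphi,\qquad \cL u=\div\Sigma(u).
\]
The space $\cH$ consists of the vector fields on $\Omega$ which are $H^1$ in $\mf$ and in $\ms$ separately. Let $\cO_\ell=\{y\in\ms\ ;\ \dist(y,\Gamma)<\ell\}$. We fix $\ell_0$ so small that the distance to $\Gamma$ is smooth on the closure of $\cO:=\cO_{\ell_0}$ and that $\overline{\cO}\subset\Omega$.

We denote by $\cV$ the Banach space of those $u\in V$ which belong to $H^3(\mf)$ and to $H^3(\cO)$, and which satisfy $\cL u\in H^1(\ms)$ and
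\begin{equation}\label{eq:green}
a(u,\varphi)=-\int_\ms\cL u\cdot\varphi-\int_\Gamma\Sigma(u)n\cdot\varphi\qquad(\varphi\in V).
\end{equation}
This identity encodes the traction free condition on $\partial\Omega\setminus\Gamma_0$. Traces of $\Sigma(u)$ on $\Gamma$ are always taken from the solid side. Finally, for an integer $N\geq3$,
\[
\cA=L^2(0,\infty;H^2(\mf))\cap H^N(0,\infty;L^2(\mf)).
\]

\subsection{Statement of the main results}
We state the results in Lagrangian variables. Let $X^0$ be a diffeomorphism from $\mf$ onto $\mf(0)$ equal to $y+w(0,y)$ on $\Gamma$, and let $X$ be the flow of $\widetilde v$ starting from $X^0$. Set $u=X-y$ in $\mf$ and $u=w$ in $\ms$. In $\mf$ we define
\[
\vt=\widetilde\theta\circ X-1,\qquad \bA=(I+\nabla u)^{-1},\qquad J=\det(I+\nabla u),\qquad \bB=J\bA^\top .
\]
By conservation of mass, $m=J\,\widetilde\rho\circ X$ is independent of time. We extend it by $m=1$ in $\ms$. Then \eqref{eq:euler}--\eqref{eq:bc} is equivalent to $u(t)\in V$ and, for all $\varphi\in V$ and $\psi\in H^1(\mf)$,
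\begin{gather}
\int_\Omega m\,\partial_{tt}u\cdot\varphi+a(u,\varphi)+\int_\mf\Big(\bS(\nabla\partial_tu\,\bA)-\pi(m/J,1+\vt)I\Big)\bB:\nabla\varphi=0,\label{eq:NL1}\\
\begin{multlined}
\int_\mf\Big(c_vm\,\partial_t\vt+(1+\vt)\pi_\theta(m/J)\,\bB:\nabla\partial_tu-J\,\bS(\nabla\partial_tu\,\bA):\nabla\partial_tu\,\bA\Big)\psi\\
+\kappa\int_\mf\bA\bB\nabla\vt\cdot\nabla\psi=0.
\end{multlined}\label{eq:NL2}
\end{gather}
The data are $m$ and
\begin{equation}\label{eq:NL3}
u(0)=u^0,\qquad\partial_tu(0)=u^1,\qquad\vt(0)=\vt^0.
\end{equation}
A \emph{strong solution} on $[0,T]$ is a solution with $J>0$ on $[0,T]\times\overline\mf$ and
\[
u\in C^2([0,T];V),\qquad u,\ \partial_tu,\ \vt\in L^2(0,T;H^3(\mf))\cap H^1(0,T;H^1(\mf)).
\]
The next definition expresses smallness and the usual compatibility conditions.

\begin{Definition}\label{def:adm}
The data $(m,u^0,u^1,\vt^0)$ are \emph{$(N,\eps)$-admissible} if there exist $u^2,\dots,u^{N+1}$ and $\vt^1,\dots,\vt^N$ such that
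\[
\|m-\orh\|_2+\sum_{j=0}^{N+1}\|u^j\|_\cV+\sum_{j=0}^N\|\vt^j\|_3\leq\eps,
\]
and such that the left-hand sides of \eqref{eq:NL1}--\eqref{eq:NL2}, evaluated at the polynomials $\sum u^jt^j/j!$ and $\sum\vt^jt^j/j!$, are $O(t^N)$ as $t\to0$ for every $\varphi$ and $\psi$.
\end{Definition}

Thus $u^j$ and $\vt^j$ are the initial time derivatives computed from the equations, and they must satisfy the differentiated boundary and transmission conditions. For instance, every sufficiently small smooth perturbation of $(\orh,0,0,0)$ supported away from $\Gamma\cup\partial\Omega$ is admissible.

\begin{Theorem}\label{th:main}
There exist an integer $N\geq3$, depending only on $\Omega$, $\mf$ and $\mathsf C$, and constants $\eps_0,C>0$ with the following property. For $\eps\leq\eps_0$ and $(N,\eps)$-admissible data, the system \eqref{eq:NL1}--\eqref{eq:NL3} has a global strong solution, unique on every interval $[0,T]$. It satisfies
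\begin{equation}\label{eq:mainest}
\|u\|_{C^N_b([0,\infty);V)}+\sup_{t\geq0}\big(\|u(t)\|_3+\|\vt(t)\|_{L^\infty(\mf)}\big)+\|(\partial_tu,\nabla\partial_tu,\nabla\vt)\|_\cA\leq C\eps .
\end{equation}
In particular, $X(t,\cdot)$ is a $C^1$-diffeomorphism from $\overline\mf$ onto $\overline{\mf(t)}$, and the density and the temperature stay positive. Moreover, as $t\to\infty$,
\begin{gather*}
u(t)\to u_\infty\ \text{ in }V\text{ and in }H^3(\mf),\qquad \partial_tu(t)\to0\ \text{ in }V\text{ and in }C^1(\overline\mf),\\
m/J(t)\to\rho_\infty,\qquad 1+\vt(t)\to\theta_\infty\quad\text{uniformly in }\mf,
\end{gather*}
where $\rho_\infty$ and $\theta_\infty$ are constants and $(u_\infty,\theta_\infty-1)$ is a stationary solution.
\end{Theorem}

The second result shows that Theorem \ref{th:main} covers situations in which decay estimates are not available.

\begin{Theorem}\label{th:slow}
Assume that $\Omega$ is the unit ball, that $\Gamma_0=\partial\Omega$ and that the solid is isotropic. The cavity $\mf$ is arbitrary. Fix $N'\geq N$ and $\eps\in(0,\eps_0]$.
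\begin{enumerate}
\item There is $c>0$ such that, for every $T\geq3$, some solution with $(N',\eps)$-admissible data satisfies
\[
\sup_{t\geq T}\|\partial_tu(t)\|_{L^2(\Omega)}\geq c\,\eps\,(\log T)^{-N'-3}.
\]
\item The supremum of $\displaystyle\int_0^\infty\big(\|\partial_tu\|_{H^1(\mf)}+\|\partial_t\vt\|_{L^2(\mf)}\big)\,dt$ over the solutions with $(N',\eps)$-admissible data is infinite.
\end{enumerate}
\end{Theorem}

\begin{Remark}
We comment on the scope of these statements.
\begin{enumerate}
\item The initial displacement need not vanish, and the total mass and energy are not prescribed. Hence the limit state differs in general from the reference state.
\item The integer $N$ comes from a propagation of smallness argument. We have not tried to compute or optimize it.
\item The proof uses that the solid is linear and homogeneous and that the fluid is compressible. We claim nothing about nonlinear elasticity or about incompressible fluids.
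\end{enumerate}
\end{Remark}

As in \cite{HMTT,MT}, we eliminate the transport of the density by Lagrangian variables, keep the fluid and the structure coupled in the linearization, treat mean values separately and conclude by a contraction argument. The exponential stability used in those papers is replaced by two other arguments.

The first concerns regularity in space. The energy identity bounds the fluid velocity in $L^2(0,\infty;H^1(\mf))$, however slowly the solid releases its energy. To pass from $H^1$ to $H^3$ by elliptic regularity, one needs a similar bound for the elastic field near $\Gamma$. At the time frequency $\tau$, that field can be exponentially larger in the wall than in the fluid. We show that it is only polynomially larger in a layer around $\Gamma$ whose width is a negative power of $|\tau|$. This costs a fixed number of time derivatives, and the energy identity provides those without loss.

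The second concerns the flow. Although the velocity is not controlled in $L^1(0,\infty)$, the displacement is the sum of a square integrable function and a function of bounded variation in time. The product of two oscillations is integrable and feeds the drift. The product of a drift and an oscillation is handled by an integration by parts in time. This class is therefore preserved by the nonlinear terms.

Section \ref{sec:back} recalls two classical facts about analytic functions. Section \ref{sec:wall} contains the estimate for the wall. Section \ref{sec:global} introduces the function spaces, establishes maximal regularity and proves Theorem \ref{th:main}. Theorem \ref{th:slow} is proved in Section \ref{sec:slow}.

\section{Some background on analytic solutions of elliptic systems}\label{sec:back}

From now on we write $\Lambda=1+|\lambda|$ for $\lambda\in\C$. The symbol $\mathbb M(\xi)$ of $-\cL$ is a real symmetric matrix, quadratic in $\xi$, and $\mathbb M(\xi)\geq c|\xi|^2I$ for $\xi\in\R^3$.

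\begin{Lemma}\label{lem:an}
There exist $c_0\in(0,1)$ and $C$, depending only on $\mathsf C$, such that the following holds. If $\lambda\in\C$ and $h\in L^2(B(x,r))$ solves $\lambda^2h=\cL h$, then $h$ extends holomorphically to $\{\zeta\in\C^3\ ;\ |\zeta-x|<c_0r\}$, and on this set
\[
|h|\leq Ce^{|\lambda|r}r^{-3/2}\|h\|_{L^2(B(x,r))}.
\]
\end{Lemma}

\begin{proof}
The function $e^{i\lambda s}h(y)$ is annihilated by $\partial_s^2+\cL$. This is a homogeneous elliptic operator on $\R^4$ whose coefficients are constant and independent of $\lambda$. Its solutions in the unit ball extend holomorphically to a fixed complex ball, where they are bounded by a constant times their $L^2$ norm \cite{MN}. It remains to rescale the ball of center $(x,0)$ and radius $r$.
\end{proof}

\begin{Lemma}\label{lem:two}
There is $\sigma\in(0,1)$ such that the following holds. Let $\phi$ be holomorphic in the unit disc with values in $\C^3$, let $|\phi|\leq1$, and let $\eta\in(0,1]$.
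\begin{enumerate}
\item If $|\phi|\leq\eta$ on $(-\frac18,\frac18)$, then $|\phi|\leq\eta^\sigma$ on $[-\frac14,\frac14]$.
\item If $|\phi|\leq\eta$ on $(-1,0]$, then $|\phi(s)|\leq\eta^{1-2\sqrt s}$ for $s\in[0,1)$.
\end{enumerate}
\end{Lemma}

Both statements follow from the two-constants theorem \cite[Section 4.3]{Ran}, applied to the subharmonic function $\log|\phi|$. For the second one, the harmonic measure of the unit circle at $s$, in the disc slit along $(-1,0]$, is $\frac4\pi\arctan\sqrt s\leq2\sqrt s$.

\section{An estimate for the wall near the interface}\label{sec:wall}

In this section $\Sigma$ and $\cL$ act on the whole of $\Omega$.

\begin{Proposition}\label{pr:wall}
There exist $M\geq1$, $\ell_1\in(0,\ell_0]$ and $C>0$, depending only on $\Omega$, $\mf$ and $\mathsf C$, with the following property. Let $\lambda\in\C$ and let $u\in V$ satisfy
\begin{equation}\label{eq:helm}
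\lambda^2\int_\Omega u\cdot\varphi+\int_\Omega\Sigma(u):\nabla\varphi=\int_\Omega f_0\cdot\varphi+\int_\mf\Psi:\nabla\varphi\qquad(\varphi\in V),
\end{equation}
where $\|u\|_{L^2(\mf)}+\|f_0\|_{L^2(\Omega)}+\|\Psi\|_{L^2(\mf)}\leq1$. Then
\begin{align}
\|u\|_{H^1(\Omega)}&\leq\exp(C\Lambda^M),\label{eq:exp}\\
\|u\|_{L^2(\cO_\ell)}&\leq C\Lambda^{3M+6}\qquad\text{for }\ell=\ell_1\Lambda^{-2M}.\label{eq:markov}
\end{align}
\end{Proposition}

Estimate \eqref{eq:exp} is a rough version of the exponential bounds behind logarithmic decay \cite{LR}. The step from \eqref{eq:exp} to \eqref{eq:markov} follows the principle, familiar from Donnelly and Fefferman \cite{DF}, that an analytic function with such a growth bound behaves like a polynomial of degree $\Lambda^M$. The width $\Lambda^{-2M}$ is the scale of Markov's inequality for that degree.

\begin{proof}
\textbf{Step 1: removal of the source.}
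Let $k=f_0\mathbf 1_\Omega-\div(\Psi\mathbf 1_\mf)$. It is supported in $\overline\Omega$ and bounded in $H^{-1}(\R^3)$. We use the classical contour construction for the Malgrange--Ehrenpreis theorem.

Put $L(\zeta)=\lambda^2I+\mathbb M(\zeta)$. For fixed $\xi'=(\xi_2,\xi_3)\in\R^2$, the determinant of $L(\zeta_1,\xi')$ is a polynomial of degree $6$ in $\zeta_1$, with leading coefficient $\det\mathbb M(e_1)>0$. Let $j(\xi')$ be the least $j\in\{0,\dots,6\}$ whose distance to the imaginary part of each root is at least $\frac12$. At $\zeta=(\xi_1+ij(\xi'),\xi')$ we have $|\det L(\zeta)|\geq c$, with $c$ independent of $\lambda$.

For a large fixed $R$, ellipticity gives $|L(\zeta)^{-1}|\leq C|\xi|^{-2}$ if $|\xi|\geq R\Lambda$. Cramer's rule gives $|L(\zeta)^{-1}|\leq C\Lambda^4$ otherwise. Hence $|L(\zeta)^{-1}|\leq C\Lambda^6(1+|\xi|^2)^{-1}$. With $D=-i\nabla$, define
\[
z=\sum_{j=0}^6e^{-jy_1}\,L(D+ije_1)^{-1}\mathbf 1_{\{j(D')=j\}}\big(e^{jy_1}k\big).
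\]
Multipliers in $D'$ commute with $e^{jy_1}$. Therefore $(\lambda^2-\cL)z=k$ and $\|z\|_{H^1(\Omega)}\leq C\Lambda^6$. The function $h=u-z$ satisfies
\begin{equation}\label{eq:h}
\lambda^2h=\cL h\ \text{ in }\Omega,\qquad\|h\|_{L^2(\mf)}\leq C\Lambda^6 .
\end{equation}

\textbf{Step 2: the outer boundary.}
Let $Y=\Lambda^6+\|u\|_{L^2(\Omega)}$ and $d(x)=\dist(x,\partial\Omega)$. Taking $\varphi=\overline u$ in \eqref{eq:helm} and using Korn's inequality, we find
\begin{equation}\label{eq:H1}
\|u\|_{H^1(\Omega)}\leq C\Lambda Y.
\end{equation}
The set $\{d<s\}$ has measure at most $Cs$, and $H^1(\Omega)\subset L^6(\Omega)$. So the $L^2$ norm of $u$ on this set is at most $Cs^{1/3}\Lambda Y$. This is less than $Y/2$ for $s=c\Lambda^{-3}$ with $c$ small. With this choice,
\begin{equation}\label{eq:Y}
Y\leq C\Lambda^6+C\sup_{\{d\geq s\}}|h|.
\end{equation}

\textbf{Step 3: proof of \eqref{eq:exp}.}
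Fix $x_0\in\mf$ and decrease $c_0$ so that $B(x_0,c_0d(x_0))\subset\mf$. Let $d(x)\geq s$. Since $\Omega$ is Lipschitz, there is a chain $x_0,x_1,\dots,x_\nu=x$ such that, with $r_i=c_0d(x_i)$,
\[
|x_{i+1}-x_i|\leq r_i/16,\qquad d(x_i)\geq cs,\qquad\nu\leq C\log(2\Lambda).
\]
Indeed, one leaves $x$ along the axis of an interior cone with geometrically increasing steps, and then reaches $x_0$ in a bounded number of steps. As $r_{i+1}\leq\frac{17}{16}r_i$, we have $B(x_{i+1},r_{i+1}/8)\subset B(x_i,r_i/4)$.

By Lemma \ref{lem:an} and \eqref{eq:h}, there is $C_1$ such that $|h|\leq e^{C_1\Lambda}Y$ on each complex ball of center $x_i$ and radius $r_i$, and $|h|\leq e^{C_1\Lambda}$ on $B(x_0,r_0/8)$. Apply Lemma \ref{lem:two}(1) successively to the functions
\[
\zeta\mapsto e^{-C_1\Lambda}Y^{-1}h(x_i+\zeta r_ie),\qquad e\in\R^3,\ |e|=1.
\]
This gives $|h(x)|\leq e^{C_1\Lambda}Y^{1-\sigma^\nu}$. We have $\sigma^\nu\geq\sigma_*:=(2\Lambda)^{-C}$ and $Y\geq1$. Hence \eqref{eq:Y} yields $Y^{\sigma_*}\leq e^{C\Lambda}$, that is, $Y\leq\exp(C\Lambda^M)$ for some $M\geq1$. Together with \eqref{eq:H1}, this proves \eqref{eq:exp}.

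\textbf{Step 4: proof of \eqref{eq:markov}.}
Fix $r_*>0$ such that $2r_*$ is smaller than $c_0\dist(\Gamma,\partial\Omega)$ and than the width of a tubular neighborhood of $\Gamma$. Let $\ell_1=\min(1,\ell_0,r_*/4)$. For $y\in\Gamma$ set
\[
\phi(\zeta)=h\big(y+(r_*\zeta-\ell)n(y)\big),\qquad|\zeta|<1 .
\]
By Lemma \ref{lem:an} and Step 3, $\phi$ is holomorphic and $|\phi|\leq\exp(C\Lambda^M)$.

For $\zeta\in(-1,0]$, the ball of radius $\ell$ around the argument of $h$ lies in $\mf$. Since $|\lambda|\ell\leq1$, Lemma \ref{lem:an} and \eqref{eq:h} give
\[
|\phi(\zeta)|\leq C\ell^{-3/2}\Lambda^6\leq C\Lambda^{3M+6}.
\]
Lemma \ref{lem:two}(2) now shows that, for $0\leq\zeta\leq2\ell/r_*$,
\[
|\phi(\zeta)|\leq C\Lambda^{3M+6}\exp\big(C\Lambda^M\sqrt\ell\,\big)\leq C\Lambda^{3M+6}.
\]
Thus $|h|\leq C\Lambda^{3M+6}$ in $\cO_\ell$. Since $u=h+z$, we obtain \eqref{eq:markov}.
\end{proof}

\section{Global in time existence}\label{sec:global}

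In this section $\|m-\orh\|_2$ is small enough that $m\geq\orh/2$ in $\mf$. All constants are uniform with respect to such $m$.

\subsection{Spaces of oscillations and drifts}
For $N\geq3$ we define the Banach spaces
\begin{gather*}
\cB=\big\{b\in C_b([0,\infty);H^2(\mf))\ ;\ \partial_tb\in\cA\cap L^1(0,\infty;H^2(\mf))\big\},\\
\cE=\cA+\cB,\qquad\cD=\Big\{d\in\cA\ ;\ \int_0^td\in\cE\Big\},
\end{gather*}
with their natural norms. We have $\cA\cap L^1(0,\infty;H^2(\mf))\subset\cD\subset\cA\subset\cE$, and $\cE$ contains the time independent elements of $H^2(\mf)$. We denote by $\cE_0$ and $\cD_0$ the closed subspaces of functions whose extension by zero to $t<0$ belongs to $H^N_{\rm loc}(\R;L^2(\mf))$.

\begin{Lemma}\label{lem:alg}
Multiplication is continuous from $\cE\times\cE$ to $\cE$ and from $\cE\times\cD$ to $\cD$, and $\cE_0$ is an ideal of $\cE$. Moreover $\cE\hookrightarrow C_b([0,\infty)\times\overline\mf)$. As $t\to\infty$, the elements of $\cE$ converge uniformly in $\mf$, and those of $\cA$ converge to $0$.
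\end{Lemma}

\begin{proof}
An element $a$ of $\cA$ extends to $\R\times\R^3$ in such a way that $\varpi\,\widehat a\in L^2$, where $\varpi(\tau,\xi)=1+|\tau|^N+|\xi|^2$. Since $N\geq3$,
\[
\iint\varpi^{-2}\,d\xi\,d\tau=C\int(1+|\tau|^N)^{-1/2}\,d\tau<\infty .
\]
Hence $\widehat a\in L^1$, so $a$ is continuous and vanishes at infinity. Elements of $\cB$ converge in $H^2(\mf)$. This proves the last two assertions.

We have $\varpi(\zeta_1+\zeta_2)\leq C(\varpi(\zeta_1)+\varpi(\zeta_2))$, and $|\tau_1|^i|\tau_2|^j\leq\varpi(\zeta_1)+\varpi(\zeta_2)$ for $i+j\leq N$. Young's inequality and the algebra property of $H^2(\mf)$ give
\begin{equation}\label{eq:AA}
\|a_1a_2\|_\cA+\|a_1a_2\|_{L^1(H^2)}+\sum_{i+j\leq N}\|\partial_t^ia_1\,\partial_t^ja_2\|_{L^2(L^2)}\leq C\|a_1\|_\cA\|a_2\|_\cA .
\end{equation}
Let $b\in\cB$ and $a\in\cA$. Then $ba\in L^2(H^2)$ and $b\,\partial_t^Na\in L^2(L^2)$. The remaining terms of $\partial_t^N(ba)$ are controlled by \eqref{eq:AA}, applied to $\partial_tb$ and $a$. Thus $\cB\cdot\cA\subset\cA$. It follows that $\cB\cdot\cB\subset\cB$ and $\cE\cdot\cE\subset\cE$. To see that $\cE_0$ is an ideal, extend one factor to $t<0$ by reflection and the other by zero.

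Finally, let $d\in\cD$ and write $\int_0^td=a_1+b_1$ with $a_1\in\cA$ and $b_1\in\cB$. If $a\in\cA$, then $ad\in\cA\cap L^1(H^2)\subset\cD$. If $b\in\cB$, then $bd\in\cA$. Since $a_1(0)=-b_1(0)$, an integration by parts gives
\[
\int_0^tb\,d=b\,a_1+\Big[b(0)b_1(0)+\int_0^t\big(b\,\partial_tb_1-a_1\,\partial_tb\big)\Big].
\]
The first term is in $\cA$. The integrand in the bracket is in $\cA\cap L^1(H^2)$, so the bracket is in $\cB$. Hence $bd\in\cD$, with the corresponding bound.
\end{proof}

In particular, $\cE$ is a unital Banach algebra for an equivalent norm. Functions which are analytic near the origin act on small elements of $\cE$ through their power series.

\subsection{Linearization}
We regard the pressure as an additional unknown $q$ and consider the linear system
\begin{equation}\label{eq:L}
\begin{dcases}
\int_\Omega m\,\partial_{tt}u\cdot\varphi+a(u,\varphi)+\int_\mf\big(\bS(\nabla\partial_tu)-qI+F+H\big):\nabla\varphi=\int_\Omega f\cdot\varphi,\\
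q=-K\div u+\beta\vt+G\quad\text{in }\mf,\\
\int_\mf\big(c_vm\,\partial_t\vt+\beta\div\partial_tu-g\big)\psi+\int_\mf(\kappa\nabla\vt+Q)\cdot\nabla\psi=0,
\end{dcases}
\end{equation}
for all $\varphi\in V$ and $\psi\in H^1(\mf)$. For $U=(u,q,\vt)$ we define $\cN(U)=(F,Q,g,G,H)$ by
\begin{equation}\label{eq:N}
\begin{aligned}
F&=\bS(\nabla\partial_tu\,\bA)\bB-\bS(\nabla\partial_tu)-q_\mm(\bB-I),\qquad Q=\kappa(\bA\bB-I)\nabla\vt,\\
g&=\big(\beta I-(1+\vt)\pi_\theta(m/J)\bB\big):\nabla\partial_tu+J\,\bS(\nabla\partial_tu\,\bA):\nabla\partial_tu\,\bA,\\
G&=\pi(m/J,1+\vt)+K\div u-\beta\vt,\qquad H=-q_\av(\bB-I).
\end{aligned}
\end{equation}
The system \eqref{eq:L} with $f=0$ and with these source terms is exactly \eqref{eq:NL1}--\eqref{eq:NL2}, with $q=\pi(m/J,1+\vt)$. By Piola's identity, $\div H=0$.

Let $\cW$ be the space of triples $U$ for which
\[
\|U\|_\cW=\|u\|_{C^N_b([0,\infty);V)}+\|(u,\nabla u,q,\vt)\|_\cE+\|(\partial_tu,\nabla\partial_tu,q_\mm,\nabla\vt)\|_\cD
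\]
is finite. Let $\cR$ be the space of source terms $(F,Q,g,G,H)$ such that
\[
F,Q,g\in\cD,\qquad G,H\in\cE,\qquad\div H=0 .
\]
The subspaces $\cW_0$ and $\cR_0$ are obtained by replacing $\cE,\cD$ with $\cE_0,\cD_0$. The core of the proof is the following statement.

\begin{Theorem}\label{th:lin}
There is $N\geq3$, depending only on $\Omega$, $\mf$ and $\mathsf C$, such that the following holds. Let $(F,Q,g,G,H)\in\cR_0$, and let $f\in H^N(\R;\cH)$ be supported in $[0,1]$. Then \eqref{eq:L}, with zero initial data, has a unique solution $U\in\cW_0$, and
\begin{equation}\label{eq:maxreg}
\|U\|_\cW\leq C\big(\|(F,Q,g,G,H)\|_\cR+\|f\|_{H^N(\R;\cH)}\big).
\end{equation}
Moreover, $u(t)$ converges in $V$ as $t\to\infty$.
\end{Theorem}

We call $(P_\lambda)$ the stationary problem obtained from \eqref{eq:L} by replacing $\partial_t$ with $\lambda$. Its unknowns are $u\in V$, $q$ and $\vt\in H^1(\mf)$. Its data are $F,Q,g,G,H\in H^2(\mf)$, with $\div H=0$, and $f\in\cH$. We use the notation
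\[
v=\lambda u,\qquad\Phi=F+H-GI,\qquad\bT=\bS(\nabla v)+(K\div u-\beta\vt)I+\Phi .
\]
Take $\varphi=\overline v$ and $\psi=\overline\vt$, add the equations and keep the real part. The terms containing $\beta$ cancel, and
\begin{multline}\label{eq:enl}
\Re\lambda\Big(\int_\Omega m|v|^2+a(u,\overline u)+K\|\div u\|_0^2+c_v\int_\mf m|\vt|^2\Big)+\int_\mf\bS(\nabla v):\nabla\overline v+\kappa\|\nabla\vt\|_0^2\\
=\Re\int_\Omega f\cdot\overline v+\Re\int_\mf\big(g\overline\vt-Q\cdot\nabla\overline\vt-\Phi:\nabla\overline v\big).
\end{multline}
Here $\bS(\nabla v):\nabla\overline v\geq c|\bD v|^2$. In particular, $(P_\lambda)$ has at most one solution if $\Re\lambda>0$.

\subsection{The fluid-structure problem away from zero frequency}
The following lemma fixes the value of $N$.

\begin{Lemma}\label{lem:high}
There is $N\geq3$, depending only on $M$, with the following property. Let $\delta>0$, $\Re\lambda\geq0$ and $|\lambda|\geq\delta$. For a solution of $(P_\lambda)$, set
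\[
\sd=\|\bD v\|_0+\|\nabla\vt\|_0+\|(\Phi,Q,g)\|_0+\|f\|_\cH .
\]
Then, with $C$ depending on $\delta$ but not on $\lambda$,
\begin{align}
\|v\|_1+\|\vt\|_1&\leq C\sd,\label{eq:ha}\\
\|u\|_{H^1(\Omega)}&\leq\exp(C\Lambda^M)\,\sd,\label{eq:hb}\\
\|v\|_3+\|\vt\|_3&\leq C\|(\Phi,Q,g)\|_2+C\Lambda^N\sd.\label{eq:hc}
\end{align}
If $f=0$, then in addition $\sd\leq C\|(\Phi,Q,g)\|_0$.
\end{Lemma}

\begin{proof}
\textbf{Step 1: the energy level.}
Taking $\psi=1$ gives $|\int_\mf m\vt|\leq C\sd$. By Poincar\'e's inequality, $\|\vt\|_1\leq C\sd$. Since $\div u=\lambda^{-1}\div v$, it follows that $\|\bT\|_0\leq C\sd$.

By Korn's inequality, there is an infinitesimal rigid motion $r$ with $\|v-r\|_1\leq C\sd$. Fix a nonzero $\chi\geq0$ in $C_c^\infty(\mf)$ and take $\varphi=\chi\overline r$. We obtain
\[
|\lambda|\,\Big|\int_\mf m\chi\,v\cdot\overline r\Big|\leq C\sd\|r\|_1 .
\]
On the finite dimensional space of rigid motions, $\int m\chi|r|^2\geq c\|r\|_1^2$. Hence $\|r\|_1\leq C\sd$, which proves \eqref{eq:ha}.

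If $f=0$, then \eqref{eq:enl} and \eqref{eq:ha} give $\|\bD v\|_0^2+\|\nabla\vt\|_0^2\leq C\|(\Phi,Q,g)\|_0\,\sd$. This implies the last assertion of the lemma.

\textbf{Step 2: the wall.}
The first equation of $(P_\lambda)$ is \eqref{eq:helm} with
\[
f_0=f+\lambda(1-m)v,\qquad\Psi=\Sigma(u)-\bT .
\]
Since $1-m$ vanishes in $\ms$, Step 1 gives $\|u\|_0+\|f_0\|_{L^2(\Omega)}+\|\Psi\|_0\leq C\Lambda\sd$. Proposition \ref{pr:wall} then yields \eqref{eq:hb} and
\begin{equation}\label{eq:layer}
\|u\|_{L^2(\cO_\ell)}\leq C\Lambda^{3M+7}\sd,\qquad\ell=\ell_1\Lambda^{-2M}.
\end{equation}

\textbf{Step 3: regularity, and bounded frequencies.}
The temperature solves a Neumann problem for the Laplacian. Hence
\begin{equation}\label{eq:temp}
\|\vt\|_2\leq C\big(\Lambda\sd+\|Q\|_1\big),\qquad\|\vt\|_3\leq C\big(\Lambda\sd+\|v\|_2+\|(Q,g)\|_2\big),
\end{equation}
and it is enough to prove \eqref{eq:hc} for $v$. The displacement solves the transmission problem
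\[
\int_\mf\big(\lambda\bS(\nabla u)+K(\div u)I\big):\nabla\varphi+a(u,\varphi)=\int_\Omega(f-\lambda^2mu)\cdot\varphi+\int_\mf(\beta\vt I-\Phi):\nabla\varphi .
\]
Its coefficients are constant on each side of $\Gamma$. After multiplication by $e^{-\frac i2\arg\lambda}$, the form on the left is coercive on $H^1_0(\Omega)$, with a constant depending only on $\delta$. The regularity theorem for coercive transmission problems \cite[Chapter 4]{McL} shows that $u$ belongs to $H^3(\mf)$ and to $H^3(\cO)$. It also gives, for $\delta\leq|\lambda|\leq R$,
\[
\|u\|_3\leq C_R\big(\|u\|_{H^1(\Omega)}+\|f\|_\cH+\|\vt\|_2+\|\Phi\|_2\big).
\]
By \eqref{eq:hb} and \eqref{eq:temp}, this proves \eqref{eq:hc} in any such range.

\textbf{Step 4: large frequencies.}
Below, $p$ denotes integers depending only on $M$. Choose smooth functions $\chi_0,\dots,\chi_3$ of the distance to $\Gamma$, equal to $1$ near $\Gamma$ and vanishing outside $\cO_\ell$. We require that $\chi_{k-1}=1$ on the support of $\chi_k$ and that $|\nabla^j\chi_k|\leq C\ell^{-j}$. In $\cO$ we have
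\[
\cL(\chi_ku)=\chi_k(\lambda^2u-f)+[\cL,\chi_k]u.
\]
The estimates for the Dirichlet problem in the fixed smooth set $\cO$ give, for $k=1,2,3$,
\[
\|\chi_ku\|_{H^k(\cO)}\leq C\|u\|_k+C\Lambda^p\big(\|\chi_{k-1}u\|_{H^{k-1}(\cO)}+\|f\|_\cH\big).
\]
We combine these three inequalities with \eqref{eq:layer} and obtain
\begin{equation}\label{eq:traction}
\|\Sigma(u)n\|_{H^{3/2}(\Gamma)}\leq C\|u\|_3+C\Lambda^p\big(\|u\|_2+\sd\big).
\end{equation}

In the fluid, $\div\bT=\lambda mv-f$, and $\bT n=\Sigma(u)n$ on $\Gamma$. The estimate for the traction problem associated with $\div\bS(\nabla\,\cdot)$ therefore gives
\[
\|v\|_3\leq C\big(\Lambda\|v\|_1+\|f\|_\cH+\|\Sigma(u)n\|_{H^{3/2}(\Gamma)}+\|u\|_3+\|\vt\|_2+\|\Phi\|_2\big).
\]
Using \eqref{eq:ha}, \eqref{eq:temp}, \eqref{eq:traction} and $u=v/\lambda$, we find
\[
\|v\|_3\leq\frac C{|\lambda|}\|v\|_3+C\Lambda^p\big(\|v\|_2+\sd\big)+C\|(\Phi,Q)\|_2 .
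\]
The first term is absorbed if $|\lambda|\geq R$ with $R$ large. Since $\|v\|_2\leq C\|v\|_3^{1/2}\sd^{1/2}$, we obtain \eqref{eq:hc} with $N=\max(3,2p)$.
\end{proof}

\subsection{The fluid-structure problem near zero frequency}

\begin{Lemma}\label{lem:low}
There exist $\delta>0$ and a bounded holomorphic family of operators $\mathcal K(\lambda)$, defined for $|\lambda|<3\delta$, from $H^2(\mf)\times\cH$ to $V\times H^2(\mf)$, with the following property. If moreover $\Re\lambda>0$, the solution of $(P_\lambda)$ satisfies
\[
\Big(u\,;\ u|_\mf,\ \nabla u|_\mf,\ \frac{q_\mm}\lambda,\ \frac{\nabla\vt}\lambda,\ q,\ \vt\Big)=\mathcal K(\lambda)\Big(\frac F\lambda,\ \frac Q\lambda,\ \frac g\lambda,\ G,\ H\,;\ \frac f\lambda\Big).
\]
\end{Lemma}

\begin{proof}
Write $(F,Q,g,f)=\lambda(F',Q',g',f')$, $q=q_\av+\lambda p$ and $\vt=\vt_\av+\lambda\eta$. We look for
\begin{equation}\label{eq:Z}
u\in\cV,\qquad p\in H^2(\mf),\qquad\eta\in H^3(\mf),\qquad q_\av,\vt_\av\in\C,\qquad p_\av=\eta_\av=0 .
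\end{equation}
Because $\div H=0$, the momentum equation in $\mf$ can be divided by $\lambda$, and so can the heat equation. Problem $(P_\lambda)$ becomes
\begin{equation}\label{eq:low}
\begin{dcases}
-\cL u=\lambda f'-\lambda^2u&\text{in }\ms,\\
\Sigma(u)n+q_\av n=Hn+\lambda\big(\bS(\nabla u)-pI+F'\big)n&\text{on }\Gamma,\\
-\div\bS(\nabla u)+\nabla p=\div F'+f'-\lambda mu&\text{in }\mf,\\
K\div u+q_\av-\beta\vt_\av=G+\lambda(\beta\eta-p)&\text{in }\mf,\\
c_vm\,\vt_\av+\beta\div u-\kappa\Delta\eta=g'+\div Q'-\lambda c_vm\eta&\text{in }\mf,\\
\kappa\,\partial\eta/\partial n=-Q'\cdot n&\text{on }\Gamma.
\end{dcases}
\end{equation}
We claim that the left-hand sides define an isomorphism from the space \eqref{eq:Z} onto
\[
H^1(\ms)\times H^{3/2}(\Gamma)\times H^1(\mf)\times H^2(\mf)\times H^1(\mf)\times H^{3/2}(\Gamma).
\]

Fix arbitrary right-hand sides in this space, and set $\mathsf V(u)=\int_\Gamma u\cdot n=\int_\mf\div u$. Integrating the fourth and fifth equations over $\mf$ prescribes the two numbers
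\[
K\mathsf V(u)+|\mf|(q_\av-\beta\vt_\av)\qquad\text{and}\qquad c_v\vt_\av\int_\mf m+\beta\mathsf V(u).
\]
Hence $\vt_\av$ and $q_\av$ are affine functions of $\mathsf V(u)$, and $q_\av+K_*\mathsf V(u)$ is known, where
\[
K_*=\frac K{|\mf|}+\frac{\beta^2}{c_v\int_\mf m}>0 .
\]
By \eqref{eq:green}, the first two equations form a variational problem in $\ms$ for the form $a(u,\varphi)+K_*\mathsf V(u)\mathsf V(\varphi)$. This form is coercive, since $\ms$ is connected and $u=0$ on $\Gamma_0$. So $u|_\ms$, $q_\av$ and $\vt_\av$ are uniquely determined. Local regularity for the traction problem gives $u\in H^3(\cO)$.

The third and fourth equations are now a Stokes problem in $\mf$, with prescribed divergence in $H^2(\mf)$ and boundary value in $H^{5/2}(\Gamma)$. Its compatibility condition holds by construction. It has a unique solution $(u,p)\in H^3(\mf)\times H^2(\mf)$ with $p_\av=0$, see \cite[Chapter I]{Tem}. The last two equations are a compatible Neumann problem for $\eta$. This proves the claim.

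The terms on the right of \eqref{eq:low} which contain the unknowns define an operator that is polynomial in $\lambda$ and has norm $O(|\lambda|)$. For small $|\lambda|$, a Neumann series solves \eqref{eq:low} for all data, whether or not $\div H=0$. This defines $\mathcal K(\lambda)$. When $\div H=0$ we obtain a solution of $(P_\lambda)$, and it is the only one if $\Re\lambda>0$.
\end{proof}

\subsection{Maximal regularity of the linear system}

\begin{proof}[Proof of Theorem \ref{th:lin}]
We normalize the sum of the norms on the right of \eqref{eq:maxreg} to be $1$, and we extend all functions by zero to $t<0$.

\textbf{Step 1: finite energy solutions.}
Let
\[
E=\frac12\Big(\int_\Omega m|\partial_tu|^2+a(u,u)+K\|\div u\|_0^2+c_v\int_\mf m\vt^2\Big).
\]
The energy identity of \eqref{eq:L} is
\begin{equation}\label{eq:en}
E'+\int_\mf\bS(\nabla\partial_tu):\nabla\partial_tu+\kappa\|\nabla\vt\|_0^2=\int_\Omega f\cdot\partial_tu+\int_\mf\big(g\vt-Q\cdot\nabla\vt-\Phi:\nabla\partial_tu\big).
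\end{equation}
Put $s(t)=\|(\Phi,Q,g)\|_0+\|f\|_{L^2(\Omega)}$. By Korn's inequality, the right-hand side is bounded by half of the dissipation plus $Cs^2+Cs\sqrt E$.

The Galerkin method, together with mollification in time, gives a unique solution such that
\[
u\in C(V)\cap C^1(L^2(\Omega)),\qquad \vt\in C(L^2(\mf)),\qquad \partial_tu,\ \vt\in L^2_{\rm loc}(H^1(\mf)).
\]
It satisfies \eqref{eq:en}, and its norms on $(0,T)$ grow at most polynomially in $T$. The system is autonomous and the data are $H^N_{\rm loc}$ in time on $\R$. So the same statements hold for the time derivatives of order at most $N$. In particular, the Laplace transform of the solution, denoted by a hat, exists for $\Re\lambda>0$ and solves $(P_\lambda)$.

\textbf{Step 2: frequencies away from zero.}
Take $\delta$ from Lemma \ref{lem:low}, and let $\lambda=\gamma+i\tau$ with $0<\gamma<\delta$. For a function $z$ on $\R\times\mf$, put
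\[
[z]^2=\sup_{0<\gamma<\delta}\int_{|\tau|\geq\delta}\big(\|\widehat z(\lambda)\|_2^2+\Lambda^{2N}\|\widehat z(\lambda)\|_0^2\big)\,d\tau .
\]
Then $[z]\leq C\|z\|_\cE$ for $z\in\cE_0$. Indeed, $\partial_t^Nz\in L^2(\R;L^2(\mf))$, which controls the second term. For the first term, write $z=a+b$ with $a\in\cA$ and $b\in\cB$, and use $\widehat b=(b(0)+\widehat{\partial_tb})/\lambda$.

We claim that the quantity $\sd$ of Lemma \ref{lem:high} satisfies
\begin{equation}\label{eq:d}
\sup_{0<\gamma<\delta}\int_{|\tau|\geq\delta}\Lambda^{2N}\sd(\lambda)^2\,d\tau\leq C .
\end{equation}
By linearity, we may treat $f$ and the other data separately. If $f=0$, the claim follows from the last assertion of Lemma \ref{lem:high}. If $f$ is the only nonzero datum, we apply \eqref{eq:en} to the time derivatives of order $j\leq N$. Since $\partial_t^jf\in L^1(L^2(\Omega))$, this bounds $\bD\partial_tu$ and $\nabla\vt$ in $H^N(\R;L^2(\mf))$. Plancherel's theorem then gives \eqref{eq:d}.

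From \eqref{eq:ha}, \eqref{eq:hc}, \eqref{eq:d} and the formula for $q$, we deduce
\[
[Z]+[q]+[\vt]\leq C,\qquad\text{where }Z=(\partial_tu,\nabla\partial_tu,q_\mm,\nabla\vt)\ \text{ in }\mf .
\]
Dividing by $\lambda$, we see that the same bound holds for $\int_0^tZ$. Set
\[
\mathbf y=\Big(\int_0^tZ,\ q,\ \vt\Big),\qquad\mathbf x=\Big(\int_0^t(F,Q,g),\ G,\ H\,;\ \int_0^tf\Big).
\]
Let $\chi\in C_c^\infty(-2\delta,2\delta)$ be even and equal to $1$ on $[-\delta,\delta]$, and let $\chi(D_t)$ be the associated Fourier multiplier in time. The functions $(1-\chi(D_t))\big(e^{-\gamma t}(\mathbf y,Z)\big)$ are bounded in $L^2(\R;H^2)\cap H^N(\R;L^2)$, uniformly in $\gamma$. By Step 1 they converge as tempered distributions when $\gamma\to0$. Therefore
\begin{equation}\label{eq:hf}
\|(1-\chi(D_t))\mathbf y\|_\cA+\|(1-\chi(D_t))Z\|_\cA\leq C .
\end{equation}

\textbf{Step 3: frequencies near zero.}
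By Lemma \ref{lem:low},
\[
\chi(D_t)\big(e^{-\gamma t}(u\,;\mathbf y)\big)=k_\gamma*(e^{-\gamma t}\mathbf x),
\]
where the operator valued kernel $k_\gamma$ has Fourier transform $\chi(\tau)\mathcal K(\gamma+i\tau)$. As $\gamma\to0$, $k_\gamma$ converges to $k_0$ in the Schwartz class. Hence $\chi(D_t)(u\,;\mathbf y)=k_0*\mathbf x$.

By the definition of $\cR$, we can write $\mathbf x=\mathbf a+\mathbf b$, with values in $H^2(\mf)\times\cH$. Here $\mathbf a\in L^2(\R)$, $\mathbf b$ is bounded, and $\partial_t\mathbf b$ is the sum of an $L^1$ function and a Dirac mass at $t=0$. All the corresponding norms are at most $C$. It follows that, for every $j$ and with values in $V\times H^2(\mf)$,
\begin{equation}\label{eq:lf}
k_0*\mathbf a\in H^j(\R),\qquad k_0*\mathbf b\in C_b(\R),\qquad\partial_t(k_0*\mathbf b)\in W^{j,1}(\R).
\end{equation}
So $\chi(D_t)\mathbf y$ is bounded in $\cE$ and its time derivative is bounded in $\cA$. Combined with \eqref{eq:hf}, this gives
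\begin{equation}\label{eq:fluid}
\|(u,\nabla u,q,\vt)\|_\cE+\|Z\|_\cD\leq C .
\end{equation}
By Step 1, these functions belong to $\cE_0$ and $\cD_0$.

\textbf{Step 4: the solid.}
Apply \eqref{eq:en} to the time derivative of order $j$, for $1\leq j\leq N$. By \eqref{eq:fluid}, each integral over $\mf$ on the right pairs two elements of $L^2(0,\infty;L^2(\mf))$. So the energies of these derivatives are bounded. Together with \eqref{eq:fluid}, this bounds $\partial_t^ju$ in $C_b([0,\infty);V)$ for $1\leq j\leq N$.

For $R\geq1$, write
\[
u=\chi(D_t)u+\big(\chi(D_t/R)-\chi(D_t)\big)u+\big(1-\chi(D_t/R)\big)u .
\]
By \eqref{eq:lf}, the first term is bounded in $V$ and has a limit as $t\to\infty$. By \eqref{eq:hb} and \eqref{eq:d}, the second term belongs to $L^2(\R;V)$. Its spectrum is compact, so it tends to $0$. The third term is bounded in $V$ by $CR^{-1}\|\partial_tu\|_{L^\infty(V)}$.

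Taking $R=1$ completes the proof of \eqref{eq:maxreg}. Letting $R\to\infty$ shows that $u(t)$ converges in $V$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

\textbf{Step 1: the nonlinear terms.}
Put $\mathbf z=(m-\orh,\nabla u,\vt)\in\cE$. In \eqref{eq:N}, the terms $F$, $Q$ and the first part of $g$ are sums of products of two factors. One is an analytic function of $\mathbf z$ vanishing at $0$, and the other is a component of $(\nabla\partial_tu,q_\mm,\nabla\vt)\in\cD$. The second part of $g$ is quadratic in $\nabla\partial_tu$, with coefficients analytic in $\mathbf z$. The term $H$ is the product of $q_\av\in\cE$ and an analytic function of $\mathbf z$ vanishing at $0$. By \eqref{eq:K}, $G$ is an analytic function of $\mathbf z$ which vanishes at $0$ together with its derivatives with respect to $\nabla u$ and $\vt$.

Lemma \ref{lem:alg} therefore gives, for $\eps$ and $r$ small and $\|U\|_\cW,\|U'\|_\cW\leq r$,
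\begin{equation}\label{eq:lip}
\|\cN(U)-\cN(U')\|_\cR\leq C(r+\eps)\|U-U'\|_\cW .
\end{equation}
Since $\cE_0$ is a closed ideal, $\cN(U)-\cN(U')\in\cR_0$ whenever $U-U'\in\cW_0$.

\textbf{Step 2: the initial data.}
Let $\zeta\in C_c^\infty([0,1))$ be equal to $1$ near $0$. With the notation of Definition \ref{def:adm}, set
\[
u^\flat=\zeta\sum_ju^j\frac{t^j}{j!},\qquad\vt^\flat=\zeta\sum_j\vt^j\frac{t^j}{j!},\qquad\pi^\flat=\pi\Big(\frac m{\det(I+\nabla u^\flat)},1+\vt^\flat\Big),
\]
and $U^\flat=(u^\flat,\zeta\pi^\flat,\vt^\flat)$. Then $\|U^\flat\|_\cW\leq C\eps$.

Insert $U^\flat$ and the source terms $\cN(U^\flat)$ in \eqref{eq:L}. The defect in the second equation is $G^\flat=(1-\zeta)\pi^\flat$. It vanishes near $t=0$ and is independent of $t$ for $t\geq1$. So $G^\flat\in\cE_0$, with norm at most $C\eps$.

In the first equation we use \eqref{eq:green}. We extend the trace $\Sigma(u^\flat)|_\Gamma$ to an element of $H^2(\mf)$ and convert the integral over $\Gamma$ into integrals over $\mf$. The left-hand sides of the first and third equations then take the form
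\begin{equation}\label{eq:res}
\int_\mf F^\flat:\nabla\varphi-\int_\Omega f^\flat\cdot\varphi,\qquad\int_\mf\big(Q^\flat\cdot\nabla\psi-g^\flat\psi\big).
\end{equation}
Here $(F^\flat,Q^\flat,g^\flat\,;f^\flat)$ is a smooth function of $t\geq0$ with values in $H^2(\mf)\times\cH$. It is supported in $[0,1]$, and each of its time derivatives is $O(\eps)$.

By admissibility, both functionals in \eqref{eq:res} are $O(t^N)$. So we may subtract from $(F^\flat,Q^\flat,g^\flat\,;f^\flat)$ the product of $\zeta$ and its Taylor polynomial of degree $N-1$, without changing these functionals. After this modification, $S^\flat=(F^\flat,Q^\flat,g^\flat,G^\flat,0)$ belongs to $\cR_0$ and $f^\flat$ belongs to $H^N(\R;\cH)$, with norms at most $C\eps$.

\textbf{Step 3: the fixed point.}
For small $U^\sharp\in\cW_0$, let $\Xi(U^\sharp)$ be the solution given by Theorem \ref{th:lin} for the data
\[
\cN(U^\flat+U^\sharp)-\cN(U^\flat)+S^\flat\in\cR_0,\qquad f=f^\flat .
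\]
If $U^\sharp=\Xi(U^\sharp)$, then $U=U^\flat+U^\sharp$ solves \eqref{eq:NL1}--\eqref{eq:NL3}.

We have $\|\Xi(0)\|_\cW\leq C_2\eps$. By \eqref{eq:maxreg} and \eqref{eq:lip}, the Lipschitz constant of $\Xi$ on the ball of radius $2C_2\eps$ is at most $C\eps$. For $\eps\leq\eps_0$ small, $\Xi$ is a contraction of this ball. We obtain a global strong solution with $\|U\|_\cW\leq C\eps$.

\textbf{Step 4: bounds and limits.}
In $\mf$, write $(u,\nabla u)=a+b$ with $a\in\cA$ and $b\in\cB$. Then $\partial_ta\in\cA$, so $a\in H^1(0,\infty;H^2(\mf))$. Hence $u$ is bounded by $C\eps$ in $H^3(\mf)$ and converges in that space. Together with Lemma \ref{lem:alg}, this proves \eqref{eq:mainest}. Since $u$ is small in $C^1(\overline\mf)$, the map $X(t,\cdot)$ is a diffeomorphism.

By Theorem \ref{th:lin}, $u(t)$ converges in $V$. As $u\in C^3_b([0,\infty);V)$, it follows that $\partial_tu$ and $\partial_{tt}u$ tend to $0$ in $V$. By Lemma \ref{lem:alg}, $q$ and $\vt$ converge uniformly in $\mf$, while $\partial_tu$, $\nabla\partial_tu$, $q_\mm$ and $\nabla\vt$ tend uniformly to $0$. So the limits of $q$ and $\vt$ are constants. The limit of $m/J$ is constant as well, because $q=\pi(m/J,1+\vt)$ and $\partial_\rho\pi>0$ near $(\orh,1)$. Passing to the limit in \eqref{eq:NL1} shows that the limit state is stationary.

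\textbf{Step 5: uniqueness.}
Let $(u',\vt')$ be another strong solution on $[0,T]$ with the same data. Set $w=u-u'$, $\eta=\vt-\vt'$ and
\[
\omega(t)=1+\|(\nabla\partial_tu,\nabla\partial_tu',\nabla\vt')\|_{L^\infty(\mf)}\in L^2(0,T).
\]
The functions $\nabla u'$, $1/J'$ and $\vt'$ are bounded on $[0,T]\times\mf$. So the differences of the fluid stresses, of the heat fluxes and of the heat sources are, respectively,
\begin{gather*}
\bS(\nabla\partial_tw\,\bA)\bB+O(\omega|\nabla w|+|\eta|),\qquad\kappa\bA\bB\nabla\eta+O(\omega|\nabla w|),\\
O\big(\omega|\nabla\partial_tw|+\omega^2|\nabla w|+\omega|\eta|\big).
\end{gather*}
Here $\bA$ and $\bB$ belong to the small solution $u$, so they are close to $I$. Test the differences of the equations with $\partial_tw$ and $\eta$, and use Korn's and Young's inequalities. The quantity
\[
e=\int_\Omega m|\partial_tw|^2+a(w,w)+c_v\int_\mf m\eta^2+\|\nabla w\|_0^2
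\]
then satisfies $e'\leq C\omega^2e$ and $e(0)=0$. By Gronwall's lemma, $w=0$ and $\eta=0$. \qed

\section{Slow decay in a trapping geometry}\label{sec:slow}

We prove Theorem \ref{th:slow} with whispering gallery modes. Let $j_k$ be the spherical Bessel function of order $k$, let $z_k$ be its first positive zero, and let $Y_k$ be a real spherical harmonic of degree $k$. The function $\phi_k=j_k(z_k|y|)Y_k(y/|y|)$ is a Dirichlet eigenfunction of the Laplacian in $\Omega$. It is classical that $z_k/k\to1$ and that, for each $r<1$,
\[
\|\phi_k\|_{H^1(B(0,r))}\leq Ce^{-ck}\|\phi_k\|_{L^2(\Omega)},
\]
see for instance \cite{GN}.

Let $e_k$ be the multiple of $y\times\nabla\phi_k$ with unit norm in $L^2(\Omega)$. It is divergence free, and its components have the same form as $\phi_k$. Since the solid is isotropic, we have for large $k$
\begin{equation}\label{eq:wg}
\cL e_k=-\omega_k^2e_k,\qquad e_k|_{\partial\Omega}=0,\qquad\|e_k\|_{H^s(\Omega)}\leq C_sk^s,\qquad\omega_k^2\|e_k\|_{H^1(\mf)}\leq Ce^{-c_1k},
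\end{equation}
where $\omega_k\geq1$ is comparable to $k$.

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ near $\overline\mf$ and to $1$ near $\partial\Omega$. Take
\[
m=\orh\ \text{ in }\mf,\qquad u^0=0,\qquad\vt^0=0,\qquad u^1=a_k\chi e_k,\qquad a_k=c_2\,\eps\,k^{-N'-3}.
\]
For small $c_2$, these data are $(N',\eps)$-admissible, with $u^{2i}=0$, $u^{2i+1}=a_k\cL^i(\chi e_k)$ and $\vt^j=0$. They are then also $(N,\eps)$-admissible.

Let $(u,\vt)$ be the solution given by Theorem \ref{th:main}, and put $x(t)=\int_\Omega m\,u\cdot e_k$. Then $x(0)=0$, and $x'(0)\geq a_k/2$ for large $k$. We take $\varphi=e_k$ in \eqref{eq:NL1} and use $\int_\Omega\Sigma(u):\nabla e_k=\omega_k^2\int_\Omega u\cdot e_k$. This gives
\begin{equation}\label{eq:ode}
x''+\omega_k^2x=R_1+R_2,
\end{equation}
where
\begin{align*}
R_1&=-\int_\mf\bS(\nabla\partial_tu\,\bA)\bB:\nabla e_k,\\
R_2&=\int_\mf\omega_k^2(m-1)\,u\cdot e_k+\big(\Sigma(u)+\pi(m/J,1+\vt)\bB\big):\nabla e_k .
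\end{align*}
We have $R_2(0)=0$. By \eqref{eq:mainest} and \eqref{eq:wg},
\begin{equation}\label{eq:R}
|R_1|+|R_2|\leq C\eps e^{-c_1k},\qquad|R_1|+|R_2'|\leq Ce^{-c_1k}\big(\|\partial_tu\|_1+\|\partial_t\vt\|_0\big).
\end{equation}

Duhamel's formula and the first bound in \eqref{eq:R} give
\[
|x'(t)-x'(0)\cos\omega_kt|\leq C\eps\,t\,e^{-c_1k}.
\]
Given $T\geq3$, let $k=\lceil C_3\log T\rceil$ with $C_3$ large, and choose $t\in[T,T+2\pi]$ such that $\cos\omega_kt=1$. Then $x'(t)\geq a_k/4$. Since $|x'|\leq C\|\partial_tu\|_{L^2(\Omega)}$, assertion (1) follows.

For assertion (2), set $z=x'+i(\omega_kx-R_2/\omega_k)$. By \eqref{eq:ode},
\[
z'=i\omega_kz+R_1-iR_2'/\omega_k,\qquad z=x'+i(R_1-x'')/\omega_k .
\]
The second formula and Step 4 of the proof of Theorem \ref{th:main} show that $z(t)\to0$ as $t\to\infty$. The first formula and \eqref{eq:R} then give
\[
\frac{a_k}2\leq|z(0)|\leq Ce^{-c_1k}\int_0^\infty\big(\|\partial_tu\|_1+\|\partial_t\vt\|_0\big)\,dt .
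\]
Since $a_ke^{c_1k}\to\infty$ as $k\to\infty$, the proof is complete. \qed

\begin{thebibliography}{99}

\bibitem{BG} {\sc M.~Boulakia and S.~Guerrero}, {\em Regular solutions of a problem coupling a compressible fluid and an elastic structure}, J. Math. Pures Appl., 94 (2010), pp.~341--365.

\bibitem{BGT} {\sc M.~Boulakia, S.~Guerrero, and T.~Takahashi}, {\em Well-posedness for the coupling between a viscous incompressible fluid and an elastic structure}, Nonlinearity, 32 (2019), pp.~3548--3592.

\bibitem{Cou} {\sc D.~Coutand}, {\em Global existence and convergence near equilibrium for the moving interface problem between Navier--Stokes and the linear wave equation}, arXiv:2409.20468.

\bibitem{CS} {\sc D.~Coutand and S.~Shkoller}, {\em Motion of an elastic solid inside an incompressible viscous fluid}, Arch. Ration. Mech. Anal., 176 (2005), pp.~25--102.

\bibitem{DL} {\sc K.~Disser and M.~Luckas}, {\em Global existence and convergence to pressure waves in nonlinear fluid-structure interaction}, arXiv:2209.10982.

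\bibitem{DF} {\sc H.~Donnelly and C.~Fefferman}, {\em Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math., 93 (1988), pp.~161--183.

\bibitem{Duy} {\sc T.~Duyckaerts}, {\em Optimal decay rates of the energy of a hyperbolic-parabolic system coupled by an interface}, Asymptot. Anal., 51 (2007), pp.~17--45.

\bibitem{GN} {\sc D.~S. Grebenkov and B.-T. Nguyen}, {\em Geometrical structure of Laplacian eigenfunctions}, SIAM Rev., 55 (2013), pp.~601--667.

\bibitem{HMTT} {\sc B.~H. Haak, D.~Maity, T.~Takahashi, and M.~Tucsnak}, {\em Mathematical analysis of the motion of a rigid body in a compressible Navier--Stokes--Fourier fluid}, Math. Nachr., 292 (2019), pp.~1972--2017.

\bibitem{IKLT1} {\sc M.~Ignatova, I.~Kukavica, I.~Lasiecka, and A.~Tuffaha}, {\em On well-posedness and small data global existence for an interface damped free boundary fluid-structure model}, Nonlinearity, 27 (2014), pp.~467--499.

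\bibitem{IKLT2} {\sc M.~Ignatova, I.~Kukavica, I.~Lasiecka, and A.~Tuffaha}, {\em Small data global existence for a fluid-structure model}, Nonlinearity, 30 (2017), pp.~848--898.

\bibitem{IKO} {\sc B.~Ingimarson, I.~Kukavica, and W.~S. O\.za\'nski}, {\em Stabilization of an incompressible fluid-elastic structure system using a vacuum bubble}, arXiv:2601.13430.

\bibitem{Fat} {\sc I.~Kamoun Fathallah}, {\em Logarithmic decay of the energy for an hyperbolic-parabolic coupled system}, arXiv:0906.4178.

\bibitem{KLT} {\sc I.~Kukavica, L.~Li, and A.~Tuffaha}, {\em On the local existence of solutions to the Navier--Stokes-wave system with a free interface}, arXiv:2202.02707.

\bibitem{KO} {\sc I.~Kukavica and W.~S. O\.za\'nski}, {\em Global well-posedness and exponential decay for a fluid-structure model with small data}, arXiv:2110.15284.

\bibitem{KT} {\sc I.~Kukavica and A.~Tuffaha}, {\em Well-posedness for the compressible Navier--Stokes--Lam\'e system with a free interface}, Nonlinearity, 25 (2012), pp.~3111--3137.

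\bibitem{LR} {\sc G.~Lebeau and L.~Robbiano}, {\em Stabilisation de l'\'equation des ondes par le bord}, Duke Math. J., 86 (1997), pp.~465--491.

\bibitem{MT} {\sc D.~Maity and T.~Takahashi}, {\em Existence and uniqueness of strong solutions for the system of interaction between a compressible Navier--Stokes--Fourier fluid and a damped plate equation}, Nonlinear Anal. Real World Appl., 59 (2021), 103267.

\bibitem{Maz} {\sc G.~Mazzone}, {\em Local well-posedness of the equations governing the motion of a fluid-filled elastic solid}, arXiv:2506.22874.

\bibitem{McL} {\sc W.~McLean}, {\em Strongly elliptic systems and boundary integral equations}, Cambridge University Press, 2000.

\bibitem{MN} {\sc C.~B. Morrey, Jr. and L.~Nirenberg}, {\em On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math., 10 (1957), pp.~271--290.

\bibitem{Ran} {\sc T.~Ransford}, {\em Potential theory in the complex plane}, Cambridge University Press, 1995.

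\bibitem{RZZ} {\sc J.~Rauch, X.~Zhang, and E.~Zuazua}, {\em Polynomial decay for a hyperbolic-parabolic coupled system}, J. Math. Pures Appl., 84 (2005), pp.~407--470.

\bibitem{RV} {\sc J.-P. Raymond and M.~Vanninathan}, {\em A fluid-structure model coupling the Navier--Stokes equations and the Lam\'e system}, J. Math. Pures Appl., 102 (2014), pp.~546--596.

\bibitem{Pre} {\em Stability of both fixed and immersed fluid-elastic structure systems}, preprint, arXiv:2612.20308.

\bibitem{Tem} {\sc R.~Temam}, {\em Navier--Stokes equations. Theory and numerical analysis}, North-Holland, revised ed., 1979.

\bibitem{ZZ} {\sc X.~Zhang and E.~Zuazua}, {\em Long-time behavior of a coupled heat-wave system arising in fluid-structure interaction}, Arch. Ration. Mech. Anal., 184 (2007), pp.~49--120.

\end{thebibliography}

\end{document}
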